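\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\st}{st}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Exponential sums over orbits]{On exponential sums over orbits in modules over arbitrary finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an exponential sum over a group of units of any finite ring admits a power saving unless the character is constant on a coset of a subgroup of small index. The exponent is independent of the ring, and in particular of its additive rank. This extends Peluse's bound for orbits in $\F_p^d$ to an inverse theorem for all orbits in $\Lambda^d$, where $\Lambda$ is any finite ring.
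\end{abstract}

\maketitle

\section{Introduction}
Write $e_p(y):=e^{2\pi iy/p}$. Peluse~\cite{P} proved that if an orbit $\Orb$ of a subgroup of $\GL_d(\F_p)$ has at least $p^\delta$ points, at most $|\Orb|^{1-\beta}$ of which lie on any one affine hyperplane, then
\begin{equation}\label{peluse}
\max_{\xi\neq0}\left|\sum_{x\in\Orb}e_p(\xi\cdot x)\right|\leq p^{-\ve}|\Orb|
\end{equation}
for some $\ve=\ve_{d,\delta,\beta}>0$. The case $d=1$ is the theorem of Bourgain, Glibichuk, and Konyagin~\cite{BGK}. That theorem had already been carried over to $\F_p\times\dots\times\F_p$ and $\Z/q\Z$ by Bourgain~\cite{B1,B2}, and to all finite fields by Bourgain and Chang~\cite{BC}. Bourgain~\cite{B3} also treated finite commutative rings, for groups that concentrate neither in a proper subring nor in a coset of a proper ideal. More recently, Tang and Zhang~\cite{TZ} bounded character sums modulo powers of prime ideals in number fields of bounded degree.

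Each of these results restricts the ring, by commutativity or by a bound on its additive rank. We prove a theorem with no restriction on the ring or on the group.

\begin{theorem}\label{MT}
For every $\delta>0$ there is an $\ve=\ve_\delta>0$ with the following property. Let $R$ be a finite ring, $N\geq\max(|R|,2)$ an integer, $H\leq R^\times$, and $\chi$ an additive character of $R$. Then either
\[
\left|\sum_{h\in H}\chi(h)\right|\leq N^{-\ve}|H|,
\]
or $\chi$ is constant on a coset of a subgroup of $H$ of index at most $N^\delta$.
\end{theorem}

Applying this to the character $t\mapsto\chi(tv)$ of a matrix ring gives the following statement about orbits.

\begin{corollary}\label{orbits}
For every $d\in\N$ and $\delta>0$ there is an $\ve=\ve_{d,\delta}>0$ with the following property. Let $\Lambda$ be a finite ring, $H\leq\GL_d(\Lambda)$, $\Orb=Hv\subset\Lambda^d$ an orbit, and $\chi$ a character of $\Lambda^d$. Then either
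\[
\left|\sum_{x\in\Orb}\chi(x)\right|\leq|\Lambda|^{-\ve}|\Orb|,
\]
or $\chi$ is constant on $H'x$ for some $x\in\Orb$ and some $H'\leq H$ of index at most $|\Lambda|^{\delta}$.
\end{corollary}

To recover (\ref{peluse}), note that a subgroup of index at most $p^{\delta\beta/2}$ has more than $|\Orb|^{1-\beta}$ points in each of its orbits in $\Orb$. The corollary also covers, with a single exponent, the fields $\F_{p^n}$, the rings $\Z/q\Z$ and $\F_p[t]/(f)$, and the finite quotients of the rings of integers of all number fields.

If $H$ is abelian, then the ring that it spans, acting on the group generated by $Hv$, embeds in that group by $t\mapsto tv$. In this case the dependence on $d$ disappears as well.

\begin{corollary}\label{abelian}
Let $V$ be a finite abelian group, $\Orb$ an orbit of an abelian group $H\leq\Aut(V)$, and $\chi$ a character of $V$. Then either $|\sum_{x\in\Orb}\chi(x)|\leq|V|^{-\ve_\delta}|\Orb|$, or $\chi$ is constant on $H'x$ for some $x\in\Orb$ and some $H'\leq H$ of index at most $|V|^\delta$.
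\end{corollary}

This is false for general $H$, and the exponent in Corollary~\ref{orbits} must depend on $d$. Let $d=\lfloor p^{1/4}\rfloor$, let $H=S_d$ permute the coordinates of $V=\F_p^d$, and take $v=\xi=(1,\dots,d)$. On $Hv$, the form $\xi\cdot x$ takes integer values in $[1,d^3]$, so the average of $e_p(\xi\cdot x)$ is $1-o(1)$. If the form is constant on $H'x$, then $H'$ contains no $3$-cycle $c$, since $x-cx$ and $x-c^2x$ span the real plane of vectors with sum zero on the three coordinates moved by $c$. Bochert's argument~\cite[Section 3.3]{DM} then gives $[H:H']\geq\lceil d/2\rceil!=|V|^{1/8+o(1)}$.

As in~\cite{BGK} and~\cite{P}, we use the Balog--Szemer\'edi--Gowers Theorem to turn a large sum into an approximate group. The classification of approximate subgroups of $\GL_d(\F_p)$ used in~\cite{P} needs bounded $d$ and a prime field. Among results for general rings, Tao's sum-product theorem~\cite{T} needs few zero divisors, and that of Krupi\'nski and Machado~\cite{KM} is qualitative. We instead exploit the fact that $H$ is an exact group. Two steps make unbounded rank manageable. First, an additive subgroup that is almost preserved by many elements of a suitably chosen $H$ is close to one that is exactly preserved by a subgroup of small index (Proposition~\ref{invariant}). Second, the radical of every finite ring contains an ideal of small index and bounded nilpotency class (Proposition~\ref{radical}).

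Our proof uses the bounds of~\cite{BGK} and~\cite{BC} for a single field, and so does not reprove them. It depends on the classification of finite simple groups through a theorem of Collins~\cite{C}. Since it proceeds by compactness, it gives no explicit value of $\ve$.

Section~\ref{prelims} fixes notation and states the results that we quote. Section~\ref{almost} concerns almost invariant additive subgroups, and Section~\ref{units} shows that every large group of units has a large subgroup of one of two special types. In Section~\ref{approx}, we use these subgroups to find exact subgroups inside approximate ones. We deduce Theorem~\ref{MT} in Section~\ref{proof}.

\section{Preliminaries}\label{prelims}
Rings have an identity, which subrings share. Ideals are two-sided unless stated otherwise, and $J(R)$ is the Jacobson radical. For additive subgroups $U$ and $W$, we write $UW$ for the additive span of the products. For $H\leq R^\times$, let $R(H)$ be the additive span of $H$ and $I(H)$ that of $H-1$. Thus $I(H)$ is an ideal of the ring $R(H)=\Z1+I(H)$.

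We quote three results besides the basic sumset theory in~\cite{TV}. For a finite field $F$, call $G\leq F^\times$ {\bf $\theta$-good} if $|G|\geq|F|^\theta$ and $[G:G\cap K]\geq|F|^\theta$ for every proper subfield $K$.

\begin{theorem}[Bourgain--Glibichuk--Konyagin~\cite{BGK}, Bourgain--Chang~\cite{BC}]\label{field}
For every $\theta>0$ there is a $c>0$ such that $|\E_{g\in G}\psi(g)|\leq|F|^{-c}$ for every $\theta$-good $G\leq F^\times$ and every nontrivial additive character $\psi$ of $F$.
\end{theorem}

No constant factor is needed for small fields, because $G-1$ spans $F$.

\begin{theorem}[Collins~\cite{C}]\label{collins}
Let $F$ be a finite field and $G\leq\GL_n(F)$ absolutely irreducible. Then $G$ has normal subgroups $G''\leq G'$ such that $[G:G']\leq(2n)^{O(n)}$, $G''$ is central in $G'$, and $G'/G''$ is a possibly empty direct product of nonabelian simple groups of Lie type. The implied constant is absolute.
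\end{theorem}

This is a weak form of Collins's bound. Given that $G''$ is abelian, its centrality costs at most a factor $n!$, by Clifford's theorem.

\begin{theorem}[Blum--Luby--Rubinfeld~\cite{BLR}]\label{blr}
If a map $f$ between finite abelian groups satisfies $f(x+y)=f(x)+f(y)$ for all but a proportion $\eta$ of pairs, then $f$ agrees with a homomorphism at all but a proportion $O(\eta)$ of points.
\end{theorem}

We will work in an ultraproduct along a nonprincipal ultrafilter on $\N$, in which $N$ is an infinite integer. Unless they are called external, all sets, groups, rings, and maps are ultraproducts of finite ones, that is, internal, and have size at most $N^{O(1)}$. Results about finite objects apply to them by \L o\'s's theorem. Write $X\approx Y$ if $X/Y=N^{o(1)}$, and, following Hrushovski~\cite{Hr}, set
\[
\dim A:=\st\frac{\log|A|}{\log N}.
\]
We call $A$ {\bf small} if $\dim A=0$ and {\bf large} otherwise. A subset $B\subset A$ is {\bf dense} if $\dim B=\dim A$.

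By countable saturation, a sequence of internal conditions can be satisfied simultaneously if every finite part of it can. In particular, on a nonempty class defined by requiring certain internal quantities to be $N^{o(1)}$, a bounded dimension attains its supremum and infimum. Also, a bound $N^{o(1)}$ that holds for each member of an internal set holds uniformly. Hence a subset of $A\times B$ is dense if and only if it has dense fibres over a dense subset of $A$. We refer to this as Fubini. Choosing translates at random shows that a group is covered by a small number of left, or right, translates of any dense subset.

For subsets of an abelian group, write $A\preceq B$ if a small number of translates of $B$ cover $A$, and $A\sim B$ if $A\preceq B\preceq A$. The relation $\preceq$ is transitive and respects sums and homomorphisms. For subgroups, $U\preceq W$ means that $U\cap W$ is dense in $U$. An {\bf approximate group} is a symmetric set $A\ni0$ with $A+A\preceq A$. The following facts come from the Pl\"unnecke inequalities and Ruzsa's covering lemma.
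\begin{itemize}
\item If $\dim(X-X)=\dim X$, then $X-X$ is an approximate group.
\item If $B\preceq A$ are approximate groups of the same dimension, then $A\sim B$.
\item If $A$ is an approximate group and $U$ a subgroup, then $A_U:=(A+A)\cap U$ is an approximate group, and every $B\subset U$ with $B\preceq A$ satisfies $B\preceq A_U$.
\end{itemize}
The Balog--Szemer\'edi--Gowers Theorem says that a set $\Omega$ with additive energy $\approx|\Omega|^3$ has a dense subset $X$ with $\dim(X-X)=\dim X$.

\begin{definition}
A group $H\leq R^\times$ is {\bf connected} if $I(H')$ is dense in $I(H)$ for every dense subgroup $H'\leq H$.
\end{definition}

Every $H$ has a dense connected subgroup, namely any dense subgroup $H'$ minimizing $\dim I(H')$. Connectedness passes to dense subgroups and to images under ring homomorphisms.

\begin{lemma}\label{shift}
Let $A\subset R$, and let $S$ be dense in $H\leq R^\times$. Suppose that $hA\sim A$ for a dense set of $h\in H$, and that $Ah\sim A$ for a dense set of $h\in H$. Then there are $w\in S$ and a dense $S_1\subset Sw^{-1}$ such that $A_1:=Aw^{-1}$ satisfies $sA_1\sim A_1\sim A_1s$ for all $s\in S_1$.
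\end{lemma}
\begin{proof}
The conditions $hA\sim A$ and $Ah\sim A$ define external subgroups $G_l$ and $G_r$ of $H$. Cover $H$ by a small number of right translates of the first dense set, and by a small number of left translates of the second. Pigeonholing gives a dense $S'\subset S$ with $S'\subset G_lw\cap wG_r$ for any $w\in S'$. Take $S_1=S'w^{-1}$.
\end{proof}

\section{Almost invariant subgroups}\label{almost}
The first two lemmas are submodularity arguments in the tradition of Chermak and Delgado~\cite{CD} and Hamidoune~\cite{Ha}. The first is a quantitative version of a theorem of Schlichting~\cite{S} and Bergman and Lenstra~\cite{BL}. For additive subgroups, set $\rho(U,W):=\log[U+W:U\cap W]$.

\begin{lemma}\label{schlichting}
If a finite group $G$ acts on a finite abelian group $M$ and $W\leq M$, then some $G$-invariant $W^*\leq M$ satisfies $\rho(W^*,W)\leq\E_{g}\rho(W,gW)$.
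\end{lemma}
\begin{proof}
Let $f(U)=\E_g\rho(U,gW)$. Since $\rho(U,W)=2\log|U+W|-\log|U|-\log|W|$, we have $f(U+U')+f(U\cap U')\leq f(U)+f(U')$. So the sum $W^*$ of all minimizers of $f$ is a minimizer. It is $G$-invariant because $f$ is, and therefore $\rho(W^*,W)=f(W^*)\leq f(W)$.
\end{proof}

\begin{lemma}\label{atom}
Let $W$ be an additive subgroup of a finite left module over a finite ring $R$, let $\lambda>0$, and set $c(U)=\log|UW|-\lambda\log|U|$. Among all additive subgroups $U\leq R$, the function $c$ is minimized by a left ideal. Among those containing $1$, it is minimized by a subring.
\end{lemma}
\begin{proof}
Fix $t\in R$. For an additive subgroup $Y$ of a module, let $Y^+=Y+tY$ and $Y^-=\{y\in Y:ty\in Y\}$. Multiplication by $t$ induces an isomorphism $Y/Y^-\to Y^+/Y$, so $|Y^+||Y^-|=|Y|^2$. As $U^\pm W\subset(UW)^\pm$, it follows that
\[
c(U^+)+c(U^-)\leq2c(U).
\]
Let $U$ be a minimizer of the largest size. In the first case $U^+$ is a minimizer for every $t\in R$, so $tU\subset U$. In the second case this holds for every $t\in U$, since then $1\in U^-$.
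\end{proof}

The next lemma is an analogue for modules of a theorem of Neumann~\cite{Ne}. The idea of conditioning on one coordinate comes from Lampert's work on trilinear forms~\cite{L}.

\begin{lemma}\label{fixed}
Let $G$ act on an abelian group $M$, and suppose that $\{(g,x):gx=x\}$ is dense in $G\times M$. Then there are a dense $G'\leq G$ and $G'$-invariant subgroups $M''\leq M'\leq M$, with $M''$ small and $M'$ dense, such that $G'$ acts trivially on $M'/M''$.
\end{lemma}
\begin{proof}
Let $1/K$ be the proportion of pairs with $gx=x$, and choose such a pair uniformly at random. Let $a(g)$ be the index in $M$ of the subgroup fixed by $g$, and let $G_x$ be the stabilizer of $x$. Both $a(g)$ and $[G:G_x]$ have expectation $K\approx1$. Given $x$, the element $g$ is uniform in $G_x$. So some $G'=G_x$ satisfies
\[
[G:G']+\E_{g\in G'}a(g)\leq2K.
\]
Let $G'$ act on $M\oplus M$ by $g(y,z)=(gy,z)$. The diagonal $\Delta$ satisfies $\rho(\Delta,g\Delta)=2\log a(g)$, so Lemma~\ref{schlichting} gives an invariant $\Gamma\sim\Delta$. The first projection $M'$ of $\Gamma$ is dense, and $M'':=\{y:(y,0)\in\Gamma\}$ has at most $[\Gamma:\Gamma\cap\Delta]$ elements. Finally, if $(y,z)\in\Gamma$ and $g\in G'$, then $(gy-y,0)\in\Gamma$.
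\end{proof}

\begin{lemma}\label{subring}
Let $L,W\leq R$ be additive subgroups with $1\in L$, and suppose that $tx\in W$ for a dense set of $(t,x)\in L\times W$. Then there are a subring $U$ and a dense $W'\leq W$ such that
\[
\dim UW'-\tfrac12\dim U\leq\dim W-\tfrac12\dim L.
\]
If $W=L$, we may take $1\in W'$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{fixed} to the action $t\cdot(x,z)=(x,z+tx)$ of the additive group $L$ on $W\oplus R/W$. This gives dense subgroups $L'\leq L$ and $W'\leq W$ with $L'W'\preceq W$. That relation persists if we add $\Z1$ to $L'$ and, when $W=L$, to $W'$. Now apply Lemma~\ref{atom} to $W'$ with $\lambda=1/2$, and use $c(U)\leq c(L')$.
\end{proof}

\begin{lemma}\label{meet}
Let $U\subset R$ be a subring and let $S$ be dense in $H\leq R^\times$. If $S\preceq U$, $S^{-1}\preceq U$, and $sU\sim U$ for all $s\in S$, then $H\cap U$ is a dense subgroup of $H$.
\end{lemma}
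\begin{proof}
After passing to a dense subset of $S$, we may assume that the cosets $s+U$ and $s^{-1}+U$ do not depend on $s\in S$. Then neither does the dense subgroup $K=\{x\in U:s^{-1}x\in U\}$ of $U$. So we may further assume that $S$ lies in one coset of $K$. Then $s^{-1}s'=1+s^{-1}(s'-s)\in U$ for all $s,s'\in S$.
\end{proof}

We can now show that connected groups do not concentrate in additive subgroups of large index.

\begin{proposition}\label{spread}
If $H$ is connected, then every additive subgroup of $I(H)$ that contains a dense subset of $H-1$ is dense in $I(H)$.
\end{proposition}
\begin{proof}
Let $q$ be the characteristic of $R(H)$. By embedding $H$ in $\Z/q\Z\times R(H)$ through $h\mapsto(1,h)$, we may assume that $R:=R(H)$ is the direct sum $\Z1\oplus I(H)$. It then suffices to show that every additive subgroup $L\leq R$ containing a dense set $S\subset H$ is dense in $R$. Take such an $L$ of minimal dimension.

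As $\E_h|hS\cap S|=|S|^2/|H|$, the group $hL\cap L$ contains a dense subset of $H$ for a dense set of $h$. For these $h$, minimality gives $hL\sim L$. The same holds on the right. By Lemma~\ref{shift}, we may thus assume that $1\in L$ and $sL\sim L\sim Ls$ for all $s\in S$.

By Fubini, for a dense set of $x\in L$ the group $\{t\in L:tx\in L\}$ contains a dense subset of $S$. By minimality, it is dense in $L$. So Lemma~\ref{subring} gives a subring $U$ and a dense $L'\leq L$ with $1\in L'$ and
\[
2\dim UL'\leq\dim U+\dim L.
\]
Since $UL'$ contains both $U$ and $L'$, it follows that $U\sim UL'\sim L$.

For $w,w'\in S$, let $S'=\{h\in H:hw\in S,\ h^{-1}w'\in S\}$. The average of $|S'|/|H|$ over $w$ and $w'$ is $\E_h|hS\cap S|^2/|S|^2\geq|S|^2/|H|^2$, so we can choose $S'$ to be dense. We have $S'\subset Lw^{-1}\sim U$ and $S'^{-1}\subset Lw'^{-1}\sim U$, and $hU\sim U$ for $h\in S'\subset Sw^{-1}$. By Lemma~\ref{meet}, $H\cap U$ is dense in $H$. Since $H$ is connected, $U\supset\Z1+I(H\cap U)$ is dense in $R$, and hence so is $L$.
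\end{proof}

\begin{proposition}\label{invariant}
Let $H$ be connected, and let $W\leq R(H)$ be an additive subgroup with $sW\sim W\sim Ws$ for a dense set of $s\in H$. Then there are a dense $H'\leq H$ and a subgroup $W^*\sim W$ that is invariant under left and right multiplication by $H'$.
\end{proposition}
\begin{proof}
Let $R=R(H)$. For a dense set of $x\in W$, the group $\{t\in R:tx\in W\}$ contains $1$ and a dense subset of $H$. It is then dense in $R$, by Proposition~\ref{spread}. Apply Lemma~\ref{subring} with $L=R$. Since $UW'\supset W'$, the subring $U$ is dense in $R$ and $UW'\sim W$.

By Lemma~\ref{meet}, the group $H\cap U$ is dense. Each of its elements preserves $UW'$, and so satisfies $hW\sim W$. Repeating the argument in the opposite ring and intersecting, we get a dense $H'\leq H$ with $hWh'\sim W$ for all $h,h'\in H'$. Now apply Lemma~\ref{schlichting} to $H'\times H'$.
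\end{proof}

\section{Large groups of units}\label{units}
The nilpotency class of the radical of a finite ring can be arbitrarily large. The following proposition lets us treat it as bounded. Its proof begins with an extremal choice like that of Petridis~\cite{Pe}.

\begin{proposition}\label{radical}
For every $\eta>0$ there is an $m\in\N$ such that every finite ring $R$ has an ideal $Z\subset J(R)$ with $Z^m=0$ and $[J(R):Z]\leq|R|^\eta$.
\end{proposition}
\begin{proof}
Set $J=J(R)$ and $k=4/\eta$. Let $M$ be the character group of $R$, which is a left module under $(a\phi)(x)=\phi(xa)$. By Lemma~\ref{atom}, some left ideal $Y$ minimizes $\log|YM|-k\log|Y|$ among additive subgroups of $R$. As $(YR)M=YM$, it is a two-sided ideal. Comparing $Y$ with $R$ and with subgroups $Y_1\leq Y$ gives
\begin{equation}\label{stable}
[R:Y]\leq|R|^{1/k}\qquad\text{and}\qquad[YM:Y_1M]\leq[Y:Y_1]^k.
\end{equation}

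We claim that $|BM|\leq|B|^k$ whenever $B$ is a sum of groups $zY$ with $z\in R$. Indeed, if $B'=B+zY$ and $Y_1=\{y\in Y:zy\in B\}$, then
\[
[B'M:BM]\leq[YM:Y_1M]\leq[Y:Y_1]^k=[B':B]^k,
\]
and the claim follows by induction. For an ideal $Z$, the set $\{x:xZY=0\}$ is the common kernel of the characters in $ZYM$. It is therefore an ideal of index at most $|Z|^k$. Symmetrically, there is an ideal $Y'$ of index at most $|R|^{1/k}$ such that $\{x:Y'Zx=0\}$ has index at most $|Z|^k$ for every ideal $Z$. So the ideal
\[
K(Z):=\{x\in J\cap Y\cap Y':xZY=0=Y'Zx\}
\]
has at least $|J||R|^{-\eta/2}|Z|^{-2k}$ elements.

Start from $Z_0=0$. As long as $K(Z_a)\not\subset Z_a$, choose an ideal $E_a\subset K(Z_a)$ that is minimal subject to $E_a\not\subset Z_a$, and set $Z_{a+1}=Z_a+E_a$. Since $J$ is nilpotent, $E_aJ\neq E_a$, so $E_aJ\subset Z_a$. The process ends with an ideal $Z=\sum_aE_a$ that contains $K(Z)$, whence
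\[
|Z|^{2k+1}\geq|J||R|^{-\eta/2}.
\]
If $a\geq b$, then $E_aE_bJY\subset E_aZ_aY=0$. If $a<b$, then $Y'E_aE_b\subset Y'Z_bE_b=0$. Thus $Z^5\subset Y'Z^2JY=0$.

Now repeat the construction in $R/Z$, and so on. While the remaining radical has more than $|R|^\eta$ elements, each step divides its size by at least $|R|^{\eta/(4k+2)}$. So we stop after $r\leq(4k+2)/\eta$ steps, with an ideal whose $5^r$th power vanishes.
\end{proof}

\begin{proposition}\label{types}
Every large $H\leq R^\times$ has a large connected subgroup $H_1$ such that either
\begin{enumerate}
\item[(a)] $I(H_1)^m=0$ for some standard $m$, or
\item[(b)] $R(H_1)$ is a product of local rings, and $H_1$ has large image in the product of their residue fields.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume that there is no such subgroup of type (a). Then every large $G\leq H$ has large image in $R(G)/J(R(G))$. Otherwise $G\cap(1+J(R(G)))$ would be large. By Proposition~\ref{radical}, so would $G\cap(1+Z)$ for some ideal $Z$ with $Z^m=0$, and a dense connected subgroup of this group would have type (a).

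We first find a large nilpotent subgroup. Let $\bar H$ be the image of $H$ in
\[
R(H)/J(R(H))=\prod_iM_{n_i}(F_i).
\]
It suffices to find one in $\bar H$. Indeed, if a subgroup of $H$ is minimal subject to mapping onto a given nilpotent group, then the kernel lies in its Frattini subgroup, so it is nilpotent.

Apply Theorem~\ref{collins} to the projections $G_i$ of $\bar H$. As $|M_n(F)|=|F|^{n^2}$, there is a standard $B$ such that the product of the indices $[G_i:G_i']$, over the factors with more than $B$ elements, is at most $|\bar H|^{1/2}$. The order of the image of $\bar H$ in the remaining factors involves only primes up to $B$. If this image is large, then $\bar H$ has a large Sylow subgroup.

Otherwise, consider the elements of $\bar H$ that are trivial in the factors with at most $B$ elements and lie in $G_i'$ in all the others. They form a large normal subgroup $K$. Its image in each $G_i'/G_i''$ is normal, so, modulo a central subgroup, $K$ is a subdirect product of nonabelian simple groups of Lie type. Such a subdirect product is a direct product of simple groups $T$ of Lie type. In the defining characteristic, $T$ has a Sylow subgroup of order at least $|T|^{1/3}$. The preimage in $K$ of the product of these Sylow subgroups is large and nilpotent.

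We may thus assume that $H$ is nilpotent, and we redefine $\bar H$, $n_i$, and $F_i$ accordingly. Let $C$ be a maximal abelian normal subgroup of $\bar H$, so that $C$ is its own centralizer. We claim that $C$ is large. By Clifford's theorem, $C$ is diagonalizable over $\overline{F_i}$ in the $i$th factor, with a set $\Omega_i$ of at most $n_i$ characters. The group $\bar H/C$ acts faithfully on the disjoint union of the $\Omega_i$.

Choose $c_1,\dots,c_k\in C$ at random. For $\omega\in\Omega_i$, let $m_\omega$ count the other members of $\Omega_i$ that agree with $\omega$ at every $c_j$. Distinct characters agree on at most half of $C$, so for some choice we have
\[
\sum_\omega m_\omega\leq2^{-k}\sum_in_i^2\leq2^{-k}\log_2|R|.
\]
The centralizer of $c_1,\dots,c_k$ has index at most $|C|^k$, and it induces at most $\prod_\omega(1+m_\omega)\leq|R|^{2^{-k}}$ permutations. Hence $|\bar H|\leq|C|^{k+1}|R|^{2^{-k}}$, and a sufficiently large standard $k$ proves the claim.

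Let $H_1$ be a dense connected subgroup of the preimage of $C$. Then $R(H_1)$ is commutative modulo its radical. In a $p$-primary component $R_p$ of this ring, the image of $H_1$ is the direct product of a $p$-group $P$ and a group $Q$ of order prime to $p$. The group $P$ maps trivially to $R_p/J(R_p)$, while $Q$ maps injectively. So $Q$ is abelian, hence central in $R_p$, and the center of $R_p$ maps onto $R_p/J(R_p)$. Lifting idempotents to the center shows that $R_p$ is a product of local rings. By the first paragraph, $H_1$ has type (b).
\end{proof}

\section{Properties of adapted approximate groups}\label{approx}
Say that an approximate group $A\subset R$ is {\bf adapted} to $H\leq R^\times$ if there is a dense $S\subset H$ such that $S\preceq A$ and $sA\sim A$ for all $s\in S$. This property is preserved by ring homomorphisms. It also passes to every $H_1\leq H$, since $s^{-1}S\cap H_1$ is dense in $H_1$ for some $s\in S$. We may moreover replace $A$ by $A_{R(H_1)}$.

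As in~\cite{BKT} and~\cite{T}, we consider the multipliers of $A$,
\[
\M:=\{t\in R:tA\preceq A\}.
\]
They form an external subring that contains $S$. The next two lemmas treat the two types in Proposition~\ref{types}. In both, $H$ is large and connected, $R=R(H)$, and $A\subset R$ is adapted to $H$.

\begin{lemma}\label{typea}
If $H$ has type {\rm(a)}, then there is a large additive subgroup $W\preceq A$.
\end{lemma}
\begin{proof}
Let $u$ be a product of $j\geq0$ elements of $S-1$ such that $uH$ is large, with $j$ maximal. This is possible because $I(H)^m=0$, and we have $u\in\M$. For each $s\in S$ the orbit $u(s-1)H$ is small, so $u(s-1)(h-1)=0$ for a dense set of $h$. By Fubini and Proposition~\ref{spread}, the group $\{x\in I(H):ux(h-1)=0\}$ is dense in $I(H)$ for a dense set of $h$.

Lemma~\ref{fixed} therefore applies to the right action of $H$ on $M=uI(H)$. Let $H'$, $M'$, and $M''$ be the resulting subgroups. Since $uH\subset u+M$, the stabilizer $H''$ of $u+M'$ in $H'$ is dense. For $g,h\in H''$, we have
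\[
u(gh-1)-u(g-1)-u(h-1)=u(g-1)(h-1)\in M''.
\]
So $W:=u(H''-1)+M''$ is a subgroup, and it is large because $uH$ is. Choose a dense $S''\subset H''$ with $S''\preceq A$. Then $u(S''-1)+M''$ is dense in $W$, and thus $W\preceq uS''\preceq uA\preceq A$.
\end{proof}

\begin{lemma}\label{typeb}
If $H$ has type {\rm(b)}, then there is a large additive subgroup $W\preceq A$.
\end{lemma}
\begin{proof}
Write $R=\prod_iR_i$, where $R_i$ is local with residue field $F_i$. For a set $P$ of indices, let $F_P=\prod_{i\in P}F_i$ and let $\pi_P:R\to F_P$ be the projection. We omit the subscript on $\pi$ when $P$ contains every index. Call $P$ {\bf null} if $F_P$ is small, and call an element null if its support is. There are $O(\log N)$ indices, and a null set contains $o(\log N)$ of them. So an internal set of null elements of $\prod_iF_i$ is small.

\emph{Step 1: reduction to bounded length.} Let $\gamma=\dim\pi(H)>0$. By Proposition~\ref{radical}, choose an ideal $Z=\prod_iZ_i$ with $Z^m=0$ and $\dim(J(R)/Z)<\gamma/3$. Choose a standard integer $\ell>3\dim R/\gamma$, and call $i$ long if $|R_i|>|F_i|^\ell$. For all other $i$, we have $J(R_i)^\ell=0$.

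The group of $h\in H$ with $h_i\in1+Z_i$ for every long $i$ has index at most $N^{2\gamma/3}$, so its image under $\pi$ is large. A dense subset of this group lies in $\M$. Hence the group contains an $s\in\M$ for which $Q=\supp\pi(s-1)$ is not null. No index in $Q$ is long, and $z=(s-1)^{m+\ell}\in\M$ is a unit on $Q$ and zero elsewhere. Let $e$ be the idempotent with support $Q$. If $W\leq eR$ and $W\preceq eA$, then $zW\preceq A$ and $|zW|=|W|$. We may therefore replace $R$, $H$, $S$, and $A$ by their projections to $eR$.

We now have $|R_i|\leq|F_i|^\ell$ for all $i$. Consequently null elements of $R$ lie in $\M$, and internal sets of them are small. Also $I(H)=R$, because $s-1$ is a unit. By connectedness, $\pi_Q(H)$ is large for every set $Q$ that is not null.

We will also use the following observation. Let $t\in\M$, and let $e$ be the idempotent with support $\supp\pi(t)$. Then there is a $t^\dagger\in\M$ with $tt^\dagger=e$. Indeed, $t^\ell$ is a unit of $eR$, so $t^\ell A\preceq eA$ and these two sets have the same size. Thus $eA\sim t^\ell A\preceq A$. If $y$ is the inverse of $t^\ell$ in $eR$, then $yA=yeA\sim eA$, and we can take $t^\dagger=t^{\ell-1}y$.

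\emph{Step 2: every non-null $Q$ contains a non-null $P$ with $\pi_P(\M)=F_P$.} We begin by conditioning on one factor at a time, as Bourgain does in~\cite{B4}. Let $\alpha=\dim F_Q$. By connectedness and saturation, there is a standard $\theta>0$ such that $\dim(R/I(H'))<\alpha/2$ whenever $\dim(H/H')\leq\theta\alpha$. Take a maximal sequence of distinct indices $i_1,\dots,i_r\in Q$ such that each group
\[
G_j=\pi_{i_j}\bigl(\{h\in H:\pi_{i_1}(h)=1,\dots,\pi_{i_{j-1}}(h)=1\}\bigr)
\]
is $\theta$-good, and let $P=\{i_1,\dots,i_r\}$.

Suppose that $P$ is null. Then $H_1=\{h\in H:\pi_P(h)=1\}$ is dense. By maximality, for each $i\in Q\setminus P$ the group $\pi_i(H_1)$ has a subgroup of index less than $|F_i|^\theta$ that is trivial or lies in a proper subfield. The intersection $H'\leq H_1$ of their preimages satisfies $\dim(H/H')\leq\theta\alpha$ and $|\pi_i(I(H'))|\leq|F_i|^{1/2}$ for all these $i$. This contradicts the choice of $\theta$, so $P$ is not null.

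Let $h_1,\dots,h_k$ be independent and uniform in $H$. Given their residues at $i_1,\dots,i_{j-1}$, their residues at $i_j$ are independent and uniform on cosets of $G_j$. Let $c$ be as in Theorem~\ref{field} and $k>1/c$. By Fourier inversion in each field, $\pi_P(h_1+\dots+h_k)$ takes any given value with probability at most
\[
\prod_{i\in P}\frac{1+|F_i|^{1-ck}}{|F_i|}\leq\frac{(1+2^{1-ck})^r}{|F_P|}.
\]
Since $S$ is dense and $r=O(\log N)$, the dimension of the $k$-fold sumset of $\pi_P(S)$ tends to $\dim F_P$ as the standard integer $k$ grows. By saturation, there is an internal $E\subset\M$ with $\pi_P(E)$ dense in $F_P$.

Fix $x\in F_P$. Taking differences in a largest fibre of the map $(a,b)\mapsto xa-b$ on $\pi_P(E)^2$, we get a dense $D\subset F_P$ such that $a,xa\in\pi_P(\M)$ for all $a\in D$. Consider the sets $P'\subset P$ for which $1_{P'}$ and $x1_{P'}$ both lie in $\pi_P(\M)$. By the observation in Step 1, they include $\supp a$ for every $a\in D$. They are closed under finite unions, since $\pi_P(\M)$ is a ring. Choose one with $\dim F_{P'}$ maximal. Then every $a\in D$ is null outside $P'$, so $\dim F_P=\dim D\leq\dim F_{P'}$. Thus $x-x1_{P'}$ is null, and $x\in\pi_P(\M)$.

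\emph{Step 3: a subgroup of $\M$.} Among the sets $P$ with $\pi_P(\M)=F_P$, choose one with $\dim F_P$ maximal. Let $\mathcal K$ be the external ideal $\M\cap\ker\pi_P$ of $\M$. For $t\in\mathcal K$, the set $\supp\pi(t)$ is null. Otherwise, Step 2 would give a non-null $P'\subset\supp\pi(t)$ with $\pi_{P\cup P'}(t\M)=0\times F_{P'}$, and $P\cup P'$ would contradict maximality. Hence every product of $\ell$ elements of $\mathcal K$ is null. Let $u\in\M$ be a non-null product of as many elements of $\mathcal K$ as possible, allowing the empty product. Then every element of $u\mathcal K$ is null.

For $x\in F_P$, let $\phi(x)\in R$ be a lift that minimizes the number of translates of $A$ needed to cover $\phi(x)A$. This defines an internal map with values in $\M$. For $f=u\phi$, all the differences $f(x+y)-f(x)-f(y)$ are null. Apply Theorem~\ref{blr} to each coordinate $f_i:F_P\to R_i$, and sum with the weights $\log|F_i|$. We obtain an additive homomorphism $\psi:F_P\to R$ with
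\[
\E_x\log|F_{\supp(f(x)-\psi(x))}|=o(\log N).
\]
So $f-\psi$ is null on an internal set containing more than half of $F_P$. Every $x$ is a sum of two elements of this set, so $f(x)-\psi(x)$ is null for all $x$. It follows that $W_0:=\psi(F_P)$ lies in $\M$, and that $ut-\psi(\pi_P(t))$ is null for every $t\in\M$. In particular, $uS\preceq W_0$.

\emph{Step 4: returning to $A$.} For each $t\in W_0$ we have $tS\preceq tA\preceq A$. By Cauchy--Schwarz, $t(s-s')\in A+A$ for a dense set of $(s,s')\in S\times S$. By Fubini, there are $s'\in S$ and a dense $S'\subset S$ such that, for each $s\in S'$, this holds for a dense set of $t\in W_0$. Hence $W_0(s-s')\preceq A$ for all $s\in S'$.

Let $Q=\supp u$. As $\pi_Q(S')$ is large, we can choose $s\in S'$ so that $x=s-s'$ is a unit on a non-null set $Q'\subset Q$. If $h,h'\in S$ and $uhx=uh'x$, then $u_i(h_i-h_i')=0$ for all $i\in Q'$, which forces $\pi_{Q'}(h)=\pi_{Q'}(h')$. So $uSx$ is large. Since $uSx\preceq W_0x$, we can take $W=W_0x$.
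\end{proof}

Proposition~\ref{types} and Lemmas~\ref{typea} and~\ref{typeb} together give the result that we need.

\begin{proposition}\label{main}
If an approximate group $A\subset R$ is adapted to a large group $H\leq R^\times$, then there is a large additive subgroup $W\preceq A$. \qed
\end{proposition}

\section{Proof of Theorem~\ref{MT}}\label{proof}
We first show that the additive random walk generated by a connected group becomes as flat as possible. Norms are taken with respect to counting measure, and $*$ is additive convolution.

\begin{proposition}\label{flat}
Let $H$ be connected, let $\mu$ be the uniform probability measure on $H$, and define real numbers $D_k$ by $\|\mu^{*k}\|_2^2\approx N^{-D_k}$. Then $D_k\to\dim I(H)$ as the standard integer $k$ tends to infinity.
\end{proposition}
\begin{proof}
Write $R=R(H)$ and $I=I(H)$. Each $\mu^{*k}$ is supported on a coset of $I$, so the $D_k$ increase to a limit $D\leq\dim I$. By saturation, there is a possibly infinite $k$ with $D_k=D_{2k}=D$. Set $\nu=\mu^{*k}$, so that $\|\nu*\nu\|_2\approx\|\nu\|_2$.

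The values of $\nu$ below $(N|R|)^{-1}$ have total mass at most $1/N$. Decomposing the rest dyadically gives a level set $\Omega=\{x:\tau\leq\nu(x)<2\tau\}$ such that $f=\nu1_\Omega$ satisfies $\|f*\nu\|_2\approx\|\nu\|_2$. By Plancherel, Cauchy--Schwarz, and Young's inequality,
\[
\|f*\nu\|_2^2\leq\|f*f\|_2\|\nu*\nu\|_2\leq\|f\|_1\|f\|_2\|\nu\|_2\leq\|\nu\|_2^2.
\]
Thus $\nu(\Omega)\approx1$, $\dim\Omega=D$, and $\Omega$ has additive energy $\approx|\Omega|^3$. The Balog--Szemer\'edi--Gowers Theorem gives a dense $X\subset\Omega$ such that $A=X-X\subset I$ is an approximate group of dimension $D$.

As $\nu(X)\approx1$, some translate of $X$ contains a dense set $S\subset H$, and so $S\preceq A$. Since $\Omega$ is a union of orbits under left multiplication by $H$, we have $\E_h|hX\cap X|\geq|X|^2/|\Omega|$. Therefore $X'=hX\cap X$ is dense in $X$ for a dense set of $h$, and for these $h$ we have $hA\sim X'-X'\sim A$. The same holds on the right. By Lemma~\ref{shift}, after multiplying $A$ and $S$ by an element of $H$, we may assume that $sA\sim A\sim As$ for all $s\in S$.

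Let $W\preceq A$ be an additive subgroup of $R$ of maximal dimension. For $s\in S$ we have $W+sW+Ws\preceq A$, so $sW\sim W\sim Ws$. Take $H'$ and $W^*$ from Proposition~\ref{invariant}, and set $Z=W^*\cap I(H')$. This is an ideal of $R'=R(H')$. We have $Z\sim W$, because $W\preceq I$ and $I(H')$ is dense in $I$.

The image of $A_{R'}$ in $R'/Z$ is adapted to the image of $H'$. If the latter were large, then Proposition~\ref{main} would give a large subgroup of $R'/Z$ whose preimage $W_1$ satisfies $W_1\preceq A_{R'}+Z\preceq A$. This is impossible, as $\dim W_1>\dim W$. So $H''=H'\cap(1+Z)$ is dense in $H$, and connectedness gives
\[
\dim I=\dim I(H'')\leq\dim Z\leq\dim A=D.\qedhere
\]
\end{proof}

Now suppose that Theorem~\ref{MT} fails for some $\delta>0$. For each $j\in\N$, take a counterexample $(N_j,R_j,H_j,\chi_j)$ with $\ve=1/j$. There are only finitely many possibilities for each value of $N_j$, and a character whose average over $H_j$ has modulus $1$ is constant on $H_j$. Hence $N_j\to\infty$. In the ultraproduct,
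\[
|\E_{h\in H}\chi(h)|\approx1,
\]
while $\chi$ is not constant on any coset of a dense subgroup. Split $H$ into left cosets of a dense connected subgroup. Replacing $H$ by this subgroup and $\chi$ by $x\mapsto\chi(gx)$ for a suitable $g$, we may assume that $H$ is connected.

For a character $\psi$ of $I=I(H)$, let $b(\psi)=|\E_h\psi(h-1)|$. By Parseval's identity,
\[
\sum_\psi b(\psi)^{2k}=|I|\,\|\mu^{*k}\|_2^2\approx N^{\dim I-D_k}.
\]
For $a\in H$, let $\psi_a$ be the character $x\mapsto\chi(ax)$ of $I$. As $\psi_a(h-1)=\chi(ah)\overline{\chi(a)}$, we have $b(\psi_a)=|\E_h\chi(h)|\approx1$. So the set $\{\psi_a:a\in H\}$ has dimension at most $\dim I-D_k$ for every standard $k$, and it is small by Proposition~\ref{flat}. The stabilizer $H_1=\{a\in H:\psi_a=\psi_1\}$ is therefore dense. For $a\in H_1$ and $h\in H$,
\[
\chi(ah)=\chi(a)\psi_a(h-1)=\chi(a)\overline{\chi(1)}\chi(h).
\]
Averaging over $h$ and dividing by $\E_h\chi(h)\neq0$ gives $\chi(a)=\chi(1)$. Thus $\chi$ is constant on the dense subgroup $H_1$. This contradiction proves Theorem~\ref{MT}. \qed

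\end{document}
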